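# Amenability and the linear spread of an infection among random walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Place a Poisson system of independent continuous-time simple random walks on an infinite vertex-transitive graph $G$, and add one infected particle. Particles become infected when they share a vertex with an infected particle. Kesten and Sidoravicius proved that on $\mathbb Z^d$, at every density, the infection reaches all vertices and all particles in a ball of linearly growing radius. We prove that this holds on $G$ at every density if and only if $G$ is amenable. In particular, it holds on all amenable groups of exponential or intermediate growth. On nonamenable graphs it holds at high density and fails at low density.

## 1 Introduction

Each vertex of an infinite graph receives an independent Poisson number of particles with mean $\mu>0$, and all particles perform independent simple random walks with jump rate 1. At time 0 an infected particle is added at a vertex $o$. A healthy particle becomes infected as soon as it shares a vertex with an infected one, and nobody recovers. We say that the infection *fills the graph linearly* if there is a constant $c>0$ such that almost surely, for all large $t$,

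* every vertex within distance $ct$ of $o$ has been visited by an infected particle by time $t$, and
* every particle within distance $ct$ of $o$ at time $t$ is infected.

Kesten and Sidoravicius [KS05] proved that the infection fills $\mathbb Z^d$ linearly for every $\mu>0$, and they later obtained a shape theorem [KS08]. Dauvergne and Sly [DS] proved linear growth on $\mathbb Z^d$ when healthy and infected particles have different jump rates. Gracar and Stauffer [GS19a, GS19b] proved positive speed among uniformly elliptic conductances. Drewitz, Gallo and Gracar [DGG] proved survival under slow recovery on Sierpiński graphs. All these graphs have polynomial growth and good control of the heat kernel.

The closest result on general transitive graphs is due to Hermon, Morris, Qin and Sly [HMQS]. For lazy walks, they showed that any two particles are linked by a chain of meetings at every density exactly when the graph is amenable. The meetings in their chains need not occur in chronological order, and they single this out as the main difference from the infection model. Their proof in the amenable case uses uniqueness of infinite clusters, and it gives neither an order nor a speed. For the frog model, where healthy particles do not move, see [CL, ARHS].

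In this work we determine the transitive graphs on which the theorem of Kesten and Sidoravicius holds. To our knowledge, it was not known on any amenable graph of superpolynomial growth. Two features of $\mathbb Z^d$ are missing there. First, the proof in [KS05] steers one infected particle by a small drift, whereas on an amenable group such as $\mathbb Z_2\wr\mathbb Z^3$ a free particle already escapes at positive speed. Second, there are no boxes in which particles mix.

Throughout, $G$ is infinite, connected, locally finite and vertex-transitive.

**Theorem 1.1.** *If $G$ is amenable, then the infection fills $G$ linearly for every $\mu>0$.*

**Theorem 1.2.** *Let $G$ be nonamenable, and let $\lambda_*>0$ be its spectral gap.*

*(a) If $\mu<\lambda_*/6$, there is $c>0$ such that almost surely, for all large $t$, no infected particle is within distance $ct$ of $o$ at time $t$.*

*(b) For all sufficiently large $\mu$, the infection fills $G$ linearly.*

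Thus linear filling at all densities characterises amenability. The linear order cannot be improved (Remark 7.2). Part (a) is a routine first moment bound, and a branching comparison of this kind is indicated in [HMQS].

Section 2 fixes the notation and states two technical theorems: a finite-size criterion for linear filling, and its validity on amenable graphs. Section 3 proves the second of these. Sections 4 and 5 contain a decoupling result and a multi-scale estimate, from which Section 6 derives the criterion. Theorems 1.1 and 1.2 are proved in Section 7.

The constants $c,C\in(0,\infty)$ may change from line to line. They depend only on $G$ unless we say otherwise.

## 2 Settings and definitions

### 2.1 Random walks on transitive graphs

Let $\Delta$ be the degree of $G$, $d$ the graph distance, and $B_r(x)$ the ball of radius $r$ around $x$. Its volume $|B_r|$ is at most $\Delta^{r+1}$. Write $p_t(x,y)$ for the transition probabilities of the walk, and set
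$$p_t:=p_t(o,o),\qquad \lambda_t:=-\tfrac1t\log p_t .$$
By symmetry and Cauchy–Schwarz, $p_t(x,y)\le p_t$. By the spectral theorem, $p_t$ is decreasing and log-convex. Hence $\lambda_t$ is nonincreasing, and its limit is the spectral gap $\lambda_*\in[0,1]$. We use three classical facts.

* **(H1)** $G$ is amenable if and only if $\lambda_*=0$ [W, Section 10].
* **(H2)** $p_t\le Ct^{-1/2}$ [W, Section 14].
* **(H3)** One of two cases occurs. Either **(P)** $|B_r|\le Cr^C$ for all $r\geq 1$, or **(S)** $p_t=O(t^{-A})$ for every $A>0$. This follows from theorems of Gromov, Trofimov and Varopoulos [W, Theorem 5.11 and Section 14].

The reference treats discrete time, and averaging over the number of jumps gives the forms above. Finally,
$$\frac1\Delta\sum_{y\sim x}\big(p_t-p_t(x,y)\big)=-\partial_tp_t\le\lambda_tp_t$$
by log-convexity. All summands are nonnegative, so
$$p_t(x,y)\ge(1-\Delta\lambda_t)\,p_t\qquad\text{if }d(x,y)\le1. \tag{2.1}$$

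### 2.2 Poisson particle system

Let $P_x$ be the law of a two-sided walk $(w(t))_{t\in\mathbb R}$ with $w(0)=x$. A *population of density $\theta$* is a Poisson process $\Pi$ of trajectories with intensity $\nu=\theta\sum_xP_x$. Its law is invariant under time shifts and time reversal. We will use the Mecke formula [LP, Chapter 4]: for $f\ge0$,
$$\mathbb E\sum_{w_1,\dots,w_k\in\Pi\text{ distinct}}f(w_1,\dots,w_k,\Pi)=\int\mathbb E f\big(w_1,\dots,w_k,\Pi\cup\{w_1,\dots,w_k\}\big)\,d\nu^{\otimes k}.$$

Our system consists of a population of density $\mu$ and an independent *source* particle started from $o$. A particle $w$ is infected at time $t$ if there are particles $w_0,\dots,w_k=w$, with $w_0$ the source, and times $0\le\sigma_1\le\dots\le\sigma_k\le t$ such that $w_{i-1}(\sigma_i)=w_i(\sigma_i)$ for each $i$.

### 2.3 First level tessellation

For a large integer $T$, put
$$W=\lfloor T/100\rfloor,\quad L=T+W,\quad M=\lfloor T^{2/5}\rfloor,\quad R=2T^3,\quad t_j=jL\quad(j\in\mathbb Z).$$
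The $j$-th *window* is $I_j=\{t_j-W,\dots,t_j\}$, and the $j$-th *period* is $[t_j-W,t_{j+1}]$. If $a\in I_j$ and $b\in I_{j+1}$, then $T\le b-a\le T+2W$.

**Definition 2.1.** A *relay* from $(x,a)$ to $(y,b)$ consists of distinct particles $w_1,\dots,w_k$ and integers $a=\sigma_0<\dots<\sigma_k=b$ such that
$$w_1(a)=x,\qquad w_i(\sigma_i)=w_{i+1}(\sigma_i)\ \ (1\le i<k),\qquad w_k(b)=y.$$
A relay in the $j$-th period is *slow* if each of its particles jumps at most $T^2$ times in that period. For $S\subseteq I_j$, let $\mathcal R_j(x,S,y)$ be the set of $b\in I_{j+1}$ such that a slow relay leads from $\{x\}\times S$ to $(y,b)$.

A relay passes the infection from its starting point to its end point. The set $\mathcal R_j(x,S,y)$ grows when particles are added. A relay in one period has at most $2T$ particles, so this set depends only on the particles that lie in $B_R(x)$ at time $t_j-W$.

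### 2.4 Main results

**Definition 2.2.** The pair $(\theta,T)$ is *admissible* if a population of density $\theta$ satisfies the following for all $x,y$ with $d(x,y)\le1$ and all nonempty $S\subseteq I_0$, $S'\subseteq I_1$.

* **(A1)** $\mathbb P\big(|\mathcal R_0(x,S,y)|\ge M\big)\ge 2/T$.
* **(A2)** If $|S|,|S'|\ge M$, then $\mathbb P\big(\mathcal R_0(x,S,y)\cap S'=\emptyset\big)\le T^{-8}$.

**Theorem 2.3.** *For each $\mu_1>0$ there is $T_0=T_0(G,\mu_1)$ with the following property. If $\mu\ge\mu_1$, $T\ge T_0$ and $(\mu/18,T)$ is admissible, then the infection at density $\mu$ fills $G$ linearly.*

**Theorem 2.4.** *If $G$ is amenable and $\theta>0$, then $(\theta,T)$ is admissible for arbitrarily large $T$.*

**Strategy of the proofs.** A relay that returns near its starting point after time $T$ follows a random walk bridge, which costs $e^{-\lambda_T}$ per unit time. On an amenable graph this cost is close to 1, and the freedom to choose when to change particles pays for it. We make this precise by a second moment argument, in the spirit of those for oriented percolation [CD, BPP]. It works when $T$ is a record time of a function built from $p_t$. This choice is analogous to the extremal choice of a subgraph in [KSz].

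For Theorem 2.3 we move the infection one edge per period, using two populations in turn. While one population works, the other is refreshed by the soft local times of [PT]. We take this use of soft local times from [GS19b, DGG]. From [KS05, GS19a, DGG] we take the multi-scale comparison of each cell with earlier cells of slightly higher density. Those works count particles in boxes. We track conditional expected occupation numbers instead, which removes the need for heat kernel regularity. To reach all particles of a ball, we run the construction both forwards and backwards in time and join the two halves with a third population.

## 3 Constructing relays

In this section $G$ is amenable.

### 3.1 Choice of the scale

**Lemma 3.1.** *There are pairs of integers $(s,T)$, with $s$ arbitrarily large and $T\ge100s$, such that $\lambda:=\lambda_T$ satisfies*
$$e^{2\lambda s}\le s^{1/200}, \tag{3.1}$$
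*and such that, for all integers $0\le r\le g\le4T$ with $r\le 2T/3$,*
$$e^{\lambda r}p_g\le q(g):=C(1+g)^{-1/10}(1+g/s)^{-9}. \tag{3.2}$$

*Proof.* Put $A=40$ in case (S) and $A=2/5$ in case (P), and let $f(t)=\lambda_t-A(\log t)/t$. By (H2) and (H3), $f(t)>0$ for all $t$ beyond some integer $t_*\ge3$. By (H1), $f(t)\to0$. So there are arbitrarily large integers $T$ with $f(T)\le f(t)$ for all integers $t\in[t_*,T]$.

Take such a $T$ and an integer $t\in[t_*,2T/3]$. Since $t/\log t$ is increasing, for large $T$ we have
$$(\lambda_t-\lambda)t\ge A\Big(\log t-\frac tT\log T\Big)\ge\frac A4\log t .$$
For $t\le t_*$ we have $e^{\lambda t}p_t\le1$. Choosing $t=\min(g,\lfloor2T/3\rfloor)$ therefore gives
$$e^{\lambda r}p_g\le e^{\lambda t}p_t\le C(1+g)^{-A/4}.$$

In case (S) this implies (3.2) for every $s$. We fix $s$ first and then take $T$ so large that (3.1) holds.

In case (P), Cauchy–Schwarz gives
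$$p_T=\sum_zp_{T/2}(o,z)^2\ge\frac{P_o\big(w(T/2)\in B_T(o)\big)^2}{|B_T|}\ge\frac1{4|B_T|}.$$
Hence $\lambda\le C(\log T)/T$, and (3.1) holds for $s=\lfloor cT\rfloor$ with $c$ small. The ratio $g/s$ is then bounded, so (3.2) holds too. ∎

### 3.2 The second moment

**Proposition 3.2.** *Let $\theta\in(0,1]$, and let $(s,T)$ be as in Lemma 3.1, with $s$ large in terms of $\theta$ and $G$. Let $d(x,y)\le1$, and let $S\subseteq I_0$ and $S'\subseteq I_1$ be nonempty. A population of density $\theta$ contains a relay from $\{x\}\times S$ to $\{y\}\times S'$ with probability at least $1/(1+\kappa)$, where*
$$\kappa=C\theta^{-2}T^{1/100}\big(|S|^{-1/30}+|S'|^{-1/30}\big).$$

*Proof.* Call a relay *regular* if all its increments $\sigma_i-\sigma_{i-1}$ lie in $[s,2s)$. Give a regular relay with $k$ particles the weight $(\theta s)^{-k}$. Let $u_r$ be the probability that a renewal process started at 0, with increments uniform on $\{s,\dots,2s-1\}$, visits $r$.

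By the Mecke formula, the total weight of regular relays from $(z,t)$ to $(z',t+r)$ has mean $u_rp_r(z,z')$. This also holds for $r=0$ if we count the empty relay.

For $a\in I_0$ and $b\in I_1$, let $Z_{a,b}$ be the total weight of regular relays from $(x,a)$ to $(y,b)$, and put $n=b-a$. By (2.1) and (3.1) we have $p_n(x,y)\ge p_n/2$. Lemma A.2 then gives
$$\mathbb EZ_{a,b}\ge\frac{p_n}{8s}=\frac{e^{-\lambda_nn}}{8s}. \tag{3.3}$$
We will show that, for $a,a'\in I_0$ and $b,b'\in I_1$,
$$\frac{\mathbb E[Z_{a,b}Z_{a',b'}]}{\mathbb EZ_{a,b}\,\mathbb EZ_{a',b'}}\le1+C\theta^{-2}s^{1/100}\,\Gamma,\qquad \Gamma:=(1+|a-a'|)^{-1/30}+(1+|b-b'|)^{-1/30}. \tag{3.4}$$
The average of $\Gamma$ over $a,a'\in S$ and $b,b'\in S'$ is at most $C(|S|^{-1/30}+|S'|^{-1/30})$. The proposition then follows from the second moment inequality applied to $\sum_{a\in S,\,b\in S'}Z_{a,b}/\mathbb EZ_{a,b}$.

*Step 1: conditioning on one relay.* By the Mecke formula, the left side of (3.4) equals
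$$\mathbb E^*\big[Z_{a,b}(\Pi\cup\{w_1,\dots,w_k\})\big]\big/\,\mathbb EZ_{a,b},$$
where the added particles are independent of $\Pi$ and are sampled as follows.

1. Sample renewal times $a'=\sigma_0<\dots<\sigma_k=b'$, conditioned to hit $b'$.
2. Independently, sample a random walk bridge $\gamma$ from $(x,a')$ to $(y,b')$.
3. Let $w_i$ agree with $\gamma$ on $J_i=[\sigma_{i-1},\sigma_i]$, and extend it in both time directions by independent walks.

We fix the times $\sigma_i$ from now on, since all bounds will be uniform in them. Write $d_i(t)$ for the distance from $t$ to $J_i$.

Relays counted by $Z_{a,b}$ that use no added particle contribute 1 to (3.4). Any other relay uses distinct added particles $w_{i_1},\dots,w_{i_m}$, with $m\ge1$, during intervals $[a_l,b_l]$. These satisfy
$$a\le a_1<b_1\le a_2<\dots<b_m\le b,\qquad b_l-a_l\in[s,2s).$$
Put $b_0=a$, $a_{m+1}=b$, $w_{i_0}\equiv x$, $w_{i_{m+1}}\equiv y$ and $d_{i_0}=d_{i_{m+1}}\equiv0$. The *gaps* are $r_l=a_{l+1}-b_l$ for $0\le l\le m$, and they are filled by particles of $\Pi$. By the Mecke formula, these indices and times contribute
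$$\frac{(\theta s)^{-m}}{\mathbb EZ_{a,b}}\;\mathbb E^*\prod_{l=0}^mu_{r_l}\,p_{r_l}\big(w_{i_l}(b_l),w_{i_{l+1}}(a_{l+1})\big). \tag{3.5}$$

Let $l^*$ be the first index of a longest gap. All other gaps have length at most $n/2\le2T/3$. For $l\ne l^*$ set
$$X_l=e^{\lambda r_l}p_{r_l}\big(w_{i_l}(b_l),w_{i_{l+1}}(a_{l+1})\big).$$
Then $0\le X_l\le1$, because $\lambda\le\lambda_{r}$ for $0<r\le T$.

Now insert (3.3) into (3.5) and distribute the factor $e^{\lambda_nn}$ over the gaps and the intervals $[a_l,b_l]$. On the longest gap we use $e^{\lambda_nr}p_r\le1$, valid for $r\le n$. Elsewhere we use $\lambda_n\le\lambda$ and (3.1). It follows that (3.5) is at most
$$8s\,u_{r_{l^*}}\,\omega^m\Big(\prod_{l\ne l^*}u_{r_l}\Big)\,\mathbb E^*\prod_{l\ne l^*}X_l,\qquad \omega:=\frac{s^{1/200}}{\theta s}. \tag{3.6}$$

*Step 2: three bounds on the expectation.* Let
$$g_l=r_l+d_{i_l}(b_l)+d_{i_{l+1}}(a_{l+1})\le4T.$$
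Given $\gamma$, the added particles are independent, and each moves freely outside its own interval $J_i$. The Chapman–Kolmogorov equation and (3.2) give
$$\mathbb E^*[X_l\mid\gamma]\le e^{\lambda r_l}p_{g_l}\le q(g_l). \tag{3.7}$$
Variables $X_l$ whose indices have the same parity involve different particles, so they are independent given $\gamma$. Since $X_l\le1$, the expectation in (3.6) is bounded both by the product of the $q(g_l)$ over even $l\ne l^*$ and by the product over odd $l\ne l^*$.

For a third bound, suppose that $l^*\ne0$. We claim that
$$\mathbb E^*X_0\le C(1+|a-a'|)^{-1/10}. \tag{3.8}$$
Write $r=r_0$ and $\delta=d_{i_1}(a_1)$. Let $a'+e$ be the point of $J_{i_1}$ nearest to $a_1=a+r$. Then $|a-a'|\le r+\delta+e$ and $e\le W+r+\delta$. With $n'=b'-a'$,
$$\mathbb P^*\big(\gamma(a'+e)=z\big)\le2p_e(x,z)\frac{p_{n'-e}}{p_{n'}}\le2e^{\lambda e}p_e(x,z).$$
Summing over $z$ yields $\mathbb E^*X_0\le2e^{\lambda(r+e)}p_{r+\delta+e}$. There are two cases.

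* If $r+e\le2T/3$, this is at most $2q(r+\delta+e)$ by (3.2), and (3.8) follows.
* Otherwise $2r+\delta>2T/3-W$, so $g_0=r+\delta\ge T/4$. Then (3.8) follows from (3.7).

If $l^*=0$, then $l^*\ne m$, and the time-reversed argument gives $\mathbb E^*X_m\le C(1+|b-b'|)^{-1/10}$.

Taking the geometric mean of the three bounds, we obtain
$$\mathbb E^*\prod_{l\ne l^*}X_l\le C\,\Gamma\prod_{l\ne l^*}\bar q(g_l),\qquad\bar q(g):=q(g)^{1/3}=C(1+g)^{-1/30}(1+g/s)^{-3}. \tag{3.9}$$

*Step 3: summing over one gap.* The intervals $J_i$ have disjoint interiors and lengths at least $s$. Hence $\sum_i(1+d_i(t)/s)^{-3/2}\le C$ for every $t$. Recall from Lemma A.2 that $u_0=1$, that $u_r=0$ for $0<r<s$, and that $u_r\le1/s$ for $r\ge s$. Consequently, for every $t$,
$$\sum_{r\ge1}\sum_iu_r\,\bar q\big(r+d_i(t+r)\big)\le Cs^{-1/30},\qquad\sum_i\bar q\big(d_i(t)\big)\le C. \tag{3.10}$$

Gaps of length zero between two added particles need a better bound. Let $H=\{\sigma_0,\dots,\sigma_k\}$. If $i\ne i'$, then $t$ lies in the interior of at most one of $J_i$ and $J_{i'}$, so $d_i(t)+d_{i'}(t)\ge\operatorname{dist}(t,H)$. Thus
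$$\sum_{i'\ne i}\bar q\big(d_i(t)+d_{i'}(t)\big)\le C\big(1+\operatorname{dist}(t,H)\big)^{-1/30}.$$
The points of $H$ are at least $s$ apart. The sum of the right side over any $s$ consecutive integers $t$ is therefore at most $Cs^{1-1/30}$. Together with (3.10), this gives for all $i$ and $t'$
$$\omega\sum_{t=t'+s}^{t'+2s-1}\ \sum_{r\ge0}\ \sum_{i'\ne i}u_r\,\bar q\big(r+d_i(t)+d_{i'}(t+r)\big)\le C\theta^{-1}s^{1/200-1/30}\le\tfrac12s^{-1/40}, \tag{3.11}$$
provided $s$ is large. The time-reversed versions of (3.10) and (3.11) hold as well.

*Step 4: the total.* Fix $m$ and $l^*$, insert (3.9) into (3.6), and sum over all indices and times. We drop every constraint linking the two sides of the longest gap.

Suppose $l^*\ge1$, and consider the variables before that gap. We sum them from right to left.

* The sum over $b_{l^*}$, together with one factor $\omega$, gives $\omega s=\theta^{-1}s^{1/200}$.
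* For $l=l^*-1,\dots,1$, the sum over $(b_l,a_{l+1},i_{l+1})$, together with one factor $\omega$, is bounded by (3.11).
* The sum over $(a_1,i_1)$ is at most $C$ by (3.10).

The variables after the longest gap are treated symmetrically. In total, (3.11) is used at least $(m-2)_+$ times.

It remains to bound $su_{r_{l^*}}$. This factor is at most 1 unless all gaps vanish, in which case it equals $s$. In that case $m\ge n/(2s)\ge50$, so the powers of $s^{-1/40}$ absorb it.

Hence each pair $(m,l^*)$ contributes at most $C\theta^{-2}s^{1/100}\,\Gamma\,2^{-m}$. Summing over $m\ge1$ and $0\le l^*\le m$ proves (3.4). ∎

### 3.3 Proof of Theorem 2.4

By monotonicity we may assume $\theta\le1$. Take $(s,T)$ from Lemma 3.1 with $s$ large. Constants in this proof may depend on $\theta$.

We first show that slowness costs almost nothing. A relay from $x$ in the 0-th period that is not slow has an initial part whose last particle jumps more than $T^2$ times. There are at most $2^{2T}$ choices for the times of this part. By the Mecke formula and $\theta\le1$, the probability that such a relay exists is at most
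$$2^{2T}\,\mathbb P\big(\mathrm{Poi}(2T)>T^2\big)\le e^{-T}. \tag{3.12}$$

For (A2), split the population into 2500 independent populations of equal density. If $|S|,|S'|\ge M$, Proposition 3.2 shows that each of them fails to contain the required relay with probability at most $CT^{1/100}M^{-1/30}\le CT^{-1/300}$. The probability in (A2) is thus at most
$$(CT^{-1/300})^{2500}+e^{-T}\le T^{-8}.$$

For (A1), Proposition 3.2 and (3.12) show that each $b\in I_1$ belongs to $\mathcal R_0(x,S,y)$ with probability at least $\pi:=cT^{-1/100}$. So $|\mathcal R_0(x,S,y)|\ge\pi|I_1|/2$ with probability at least $\pi/2$. For large $T$ we have $\pi|I_1|/2\ge M$ and $\pi/2\ge2/T$. ∎

## 4 Decoupling theorem

In Sections 4–6, $G$ need not be amenable. We put $\theta=\mu/18$ and assume that $(\theta,T)$ is admissible. We also assume $T\ge T_0(G,\mu_1)$, where $T_0$ is large enough for the estimates below. Each of these estimates improves as $\mu$ increases. Split the system into independent populations $\Pi^0,\Pi^1,\Pi^2$, each of density $6\theta$.

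We use the soft local time coupling [PT, Corollary 4.4] in the following form. Let $Y_1,\dots,Y_N$ be independent random vertices with laws $f_1,\dots,f_N$, and let $E_1,\dots,E_N$ be independent exponential variables of mean 1. For a finite set $A$, the $Y_i$ can be coupled with a Poisson process of intensity $\theta$ on $A$ so that they contain it, as a multiset, with probability at least
$$\mathbb P\Big(\sum_iE_if_i(z)\ge\theta\text{ for all }z\in A\Big).$$

**Definition 4.1.** The *cell* $(x,j)$ is *good* for a population $\Pi$ if
$$\sum_{w\in\Pi}p_T\big(w(t_{j-1}),z\big)\ge3\theta\qquad\text{for all }z\in B_R(x).$$
Otherwise it is *bad*.

Since $t_{j-1}+T=t_j-W$, the sum is the expected number of particles at $z$ at the start of the $j$-th period, given the past up to time $t_{j-1}$.

**Theorem 4.2.** *Condition on $\Pi$ up to time $t_{j-1}$, suppose that $(x,j)$ is good, and discard at most one particle, chosen at that time. Let $d(x,y)\le1$, and let $S\subseteq I_j$ and $S'\subseteq I_{j+1}$ be nonempty. The set $\mathcal R=\mathcal R_j(x,S,y)$ formed from the remaining particles satisfies, under the conditional law:*

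*(i) $|\mathcal R|\ge M$ with probability at least $1/T$;*

*(ii) if $|S|,|S'|\ge M$, then $\mathcal R\cap S'=\emptyset$ with probability at most $2T^{-8}$;*

*(iii) if $|S|\ge M$, then $|\mathcal R|<M$ with probability at most $T^{-7}$.*

*Proof.* Discarding a particle lowers each sum in Definition 4.1 by at most $p_T<\theta$. So some finite family of the remaining particles, at positions $x_i$ at time $t_{j-1}$, satisfies $\sum_ip_T(x_i,z)\ge2\theta$ for all $z\in B_R(x)$.

Apply Lemma A.1 to the variables $E_ip_T(x_i,z)$, with $\sigma=2p_T$. It shows that the soft local time coupling on $B_R(x)$ fails with probability at most
$$|B_R|\exp\big(-\theta/(8p_T)\big)\le T^{-8}.$$
In case (P) the last inequality follows from (H2). In case (S) it follows from $\log|B_R|\le CT^3$ and $p_T\le CT^{-4}$.

The set $\mathcal R$ is increasing and depends only on the particles in $B_R(x)$ at time $t_j-W$. Hence (i) and (ii) follow from (A1) and (A2). For (iii), apply (ii) to $M$ disjoint subsets of $I_{j+1}$, each of size $M$. ∎

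## 5 Multi-scale analysis

Let $\mathcal F_t$ be generated by all trajectories up to time $t$. Call a sequence of random vertices $(v_j)_{j\ge0}$ *tame* if $v_0$ is deterministic, $v_j$ is $\mathcal F_{t_j}$-measurable, and
$$d(v_j,v_{j+1})\le T^2+N_j,$$
where $N_j$ is $\mathcal F_{t_{j+1}}$-measurable and is Poisson with mean $L$ given $\mathcal F_{t_j}$. Constant sequences are tame. We set $v_j=v_0$ for $j<0$.

Put $\beta=1$ in case (S) and $\beta=1/4$ in case (P). We say that an event depending on an integer $h$ is *very likely* if its complement has probability at most $C\exp(-ch^\beta)$. Here $c$ and $C$ may depend on $G$, $\mu$ and $T$, but not on $h$ or on the vertices involved.

**Proposition 5.1.** *Let $(v_j)$ be tame and let $\Pi$ be one of the three populations. It is very likely that $(v_j,j)$ is bad for $\Pi$ for at most $h/T^6$ indices $0\le j<h$.*

*Proof. Step 1: the scales.* For $k\ge0$ define
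$$\tau_k=2^kL-W,\qquad\theta_k=6\theta\Big(1-\frac1{k+2}\Big),\qquad\rho_k(z,j)=\sum_{w\in\Pi}p_{\tau_k}\big(w(t_{j-2^k}),z\big).$$
The cell $(x,j)$ is good exactly when $\rho_0(\cdot,j)\ge\theta_0$ on $B_R(x)$.

The variable $\rho_k(z,j)$ has mean $6\theta$ and variance $6\theta p_{2\tau_k}$. By Chebyshev's inequality, (H2) and Borel–Cantelli, almost surely each $(z,j)$ has $\rho_k(z,j)\ge\theta_k$ for all large $k$. Therefore, if $(v_j,j)$ is bad, then for some $k\ge0$ the event
$$D_{k,j}=\big\{\exists z\in B_R(v_j):\ \rho_k(z,j)<\theta_k\ \text{ and }\ \rho_{k+1}(z,j)\ge\theta_{k+1}\big\}$$
occurs. This event is $\mathcal F_{t_j}$-measurable.

*Step 2: one cell.* Let $i=j-2^{k+1}$. Given $\mathcal F_{t_i}$, the variable $\rho_k(z,j)$ is a sum of independent terms in $[0,p_{\tau_k}]$, and its mean is $\rho_{k+1}(z,j)$. Lemma A.1 bounds the conditional probability that a given $z$ satisfies both inequalities in $D_{k,j}$ by
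$$\exp\Big(-\frac{3\theta}{(k+3)^4\,p_{\tau_k}}\Big).$$
By tameness, $d(v_i,v_j)>4^{k+1}T^3$ has conditional probability at most $\exp(-4^kT^3)$. Outside that event, $B_R(v_j)$ lies in the ball of radius $4^{k+2}T^3$ around $v_i$. A union bound over this ball gives
$$\mathbb P(D_{k,j}\mid\mathcal F_{t_i})\le\pi_k:=\exp\big(-(2^kT)^\alpha\big), \tag{5.1}$$
where $\alpha=2$ in case (S) and $\alpha=1/3$ in case (P). Indeed, in case (S) the logarithm of the volume is at most $C4^kT^3$, while $1/p_{\tau_k}\ge c(2^kT)^4$. In case (P) it is at most $C(k+\log T)$, while $1/p_{\tau_k}\ge c(2^kT)^{1/2}$.

*Step 3: counting.* Let $Q_k$ be the number of $j\in[0,h)$ for which $D_{k,j}$ occurs, and put $h_k=hT^{-6}(k+2)^{-2}$. It suffices to show that, very likely, $Q_k\le h_k$ for all $k$.

The scales with $2^k>h$ contribute a probability of at most $h\sum_{k:\,2^k>h}\pi_k$, which is small enough.

For $2^k\le h$, split the indices into residue classes modulo $2^{k+1}$. Each class has at most $h2^{-k}$ elements. By (5.1), the count in a class is dominated by a binomial variable with success probability $\pi_k$. The exponential Markov inequality with parameter $u=(2^kT)^\alpha/2$ gives
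$$\mathbb P(Q_k>h_k)\le2^{k+1}\exp\big(-uh_k2^{-k-1}+h2^{-k}\sqrt{\pi_k}\big)\le2h\exp\big(-uh_k2^{-k-2}\big).$$
The quantity $uh_k2^{-k-2}$ is at least $ch$ in case (S) and at least $ch^{1/4}$ in case (P), with $c$ depending on $T$. There are at most $1+\log_2h$ such scales, and the claim follows. ∎

## 6 Proof of Theorem 2.3

### 6.1 Steering the infection

Start the source at a vertex $x$, and let the infection use only the source and $\Pi^0\cup\Pi^1$. Fix a target vertex $y$. Call an index $j$ *settled* if there are at least $M$ times in $I_j$ at which an infected particle is at $y$.

**Proposition 6.1.** *It is very likely that at most $d(x,y)+h/10$ of the indices $1,\dots,h$ are not settled.*

*Proof. Step 1: the construction.* We define a vertex $v_j$, a nonempty set $S_j\subseteq I_j$ and a particle $w_j$, all $\mathcal F_{t_j}$-measurable, with two properties:

* an infected particle is at $v_j$ at each time in $S_j$;
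* $w_j$ is infected at time $t_j$, and $d(w_j(t_j),v_j)\le T^2$.

Let $v_0=x$ and $S_0=\{0\}$, and let $w_0$ be the source. Given the $j$-th triple, let $v_j'$ be a neighbour of $v_j$ closer to $y$, chosen by a fixed rule. If $v_j=y$, let $v_j'=y$. Step $j$ *succeeds* if the set $\mathcal R_j(v_j,S_j,v_j')$, formed from $\Pi^{j\bmod2}$, has at least $M$ elements.

* After a success, put $v_{j+1}=v_j'$ and $S_{j+1}=\mathcal R_j(v_j,S_j,v_j')$. Let $w_{j+1}$ be the last particle of one of the corresponding slow relays.
* After a failure, put $w_{j+1}=w_j$, $v_{j+1}=w_j(t_{j+1})$ and $S_{j+1}=\{t_{j+1}\}$.

Both properties are preserved. The sequence $(v_j)$ is tame, with $N_j$ the number of jumps of $w_j$ in $(t_j,t_{j+1}]$. Call step $j$ *hot* if step $j-1$ succeeded, and *cold* otherwise; step 0 is cold. Call it *good* if $(v_j,j)$ is good for $\Pi^{j\bmod2}$.

*Step 2: conditional success probabilities.* Let $\mathcal G_0=\mathcal F_{t_{-1}}$. For $j\ge1$, let $\mathcal G_j$ be generated by $\mathcal F_{t_{j-1}}$ together with the trajectories of $\Pi^{(j-1)\bmod2}$ and of $w_{j-1}$ up to time $t_j$. These $\sigma$-algebras increase. Moreover, $\mathcal G_j$ determines $v_j$, $S_j$, the outcomes of all earlier steps, and whether step $j$ is good.

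Given $\mathcal G_j$, the particles of $\Pi^{j\bmod2}$ other than $w_{j-1}$ move independently from time $t_{j-1}$ on. By Theorem 4.2, conditionally on $\mathcal G_j$, a good cold step succeeds with probability at least $1/T$, and a good hot step fails with probability at most $T^{-7}$.

*Step 3: few failures.* Consider the steps $0,\dots,h-1$. By Proposition 5.1, Step 2 and Chernoff bounds, the following statements are all very likely.

1. At most $h/T^5$ steps are not good.
2. At most $h/T^5$ good hot steps fail.
3. Either there are fewer than $h/T^3$ good cold steps, or at least $h/(2T^4)$ of them succeed.
4. $\sum_{j<h}N_j\mathbf 1\{N_j>T^2\}\le h/20$.

Assume that they hold. Each successful cold step ends a maximal run of cold steps. Each such run begins at step 0 or just after a failed hot step. By statements 1 and 2, at most $1+2h/T^5$ cold steps succeed.

For large $h$ this excludes the second alternative in statement 3. So there are fewer than $h/T^3$ good cold steps, and the total number $F$ of failures is at most $2h/T^3$.

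By statement 4, the failures increase the distance to $y$ by at most $2T^2F+h/20$ in total. A successful step $j$ either lowers this distance by one or ends at $y$, and if it ends at $y$ then $j+1$ is settled. Hence the number of unsettled indices is at most
$$F+d(x,y)+2T^2F+h/20\le d(x,y)+h/10.\qquad∎$$

### 6.2 Reaching every particle

**Proposition 6.2.** *Let $t^*=t_h-W$ and $d(o,y)\le h/10$. Add to the system an independent two-sided walk $Y$ with $Y(t^*)=y$. It is very likely that $Y$ is infected at time $t^*$.*

*Proof.* Apply Proposition 6.1 with start and target both equal to $o$. Very likely, for all but $h/10$ indices $j\le h$, there is a set $S_j\subseteq I_j$ of $M$ times at which an infected particle is at $o$.

Next reverse time through $t\mapsto t^*-t$. This preserves the law of the populations and maps $I_i$ onto $I_{h-i}$. Apply Proposition 6.1 to the reversed system, with source $Y$ and target $o$. A chain of meetings in the reversed system is a chain of meetings in the original system, read in the opposite order. So, very likely, for all but $h/5$ indices $j\in[1,h-2]$, there is a set $S_j'\subseteq I_{j+1}$ of $M$ times with the following property: if an infected particle is at $o$ at one of these times, then $Y$ is infected by time $t^*$.

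All the sets $S_j$ and $S'_j$ are independent of $\Pi^2$. Call $j\in[1,h-2]$ *usable* if $S_j$ and $S_j'$ both exist and $(o,j)$ is good for $\Pi^2$. By Proposition 5.1, it is very likely that there are at least $h/2$ usable indices. At least $h/4$ of them then have the same parity.

Condition on all particles outside $\Pi^2$, fix a parity, and reveal $\Pi^2$ in chronological order. The $(j-2)$-th period ends at time $t_{j-1}$, and whether $j$ is usable is known at that time. By Theorem 4.2(ii), at each usable $j$ of this parity, $\Pi^2$ contains a relay from $\{o\}\times S_j$ to $\{o\}\times S_j'$ with conditional probability at least $1/2$. One such relay infects $Y$. The probability that, for one of the two parities, there are at least $h/4$ trials and all of them fail is at most $2\cdot2^{-h/4}$. ∎

### 6.3 Conclusion

Choose $\varepsilon\in(0,1/10)$ so small that $|B_{\varepsilon h}|\exp(-ch^\beta)$ is summable in $h$, for the constants $c$ of Propositions 6.1 and 6.2. This is possible because $\beta=1$ in case (S), while volumes grow polynomially in case (P).

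By Proposition 6.1 and Borel–Cantelli, almost surely for all large $h$, every vertex of $B_{\varepsilon h}(o)$ has been visited by an infected particle by time $t_h$.

By the Mecke formula and Proposition 6.2, the expected number of healthy particles in $B_{\varepsilon h}(o)$ at time $t_h-W$ is summable in $h$. The expected number of particles that are outside $B_{\varepsilon h}(o)$ at that time and enter $B_{\varepsilon h/2}(o)$ within the next $L$ time units is at most
$$\mu\sum_{r>\varepsilon h}\Delta^r\,\mathbb P\big(\mathrm{Poi}(L)\ge r/2\big),$$
which is also summable in $h$. So almost surely, for all large $h$, the ball $B_{\varepsilon h/2}(o)$ contains no healthy particle during $[t_h-W,t_{h+1}-W]$. The infection therefore fills $G$ linearly, with constant $\varepsilon/(4L)$. ∎

## 7 Spread of the infection

*Proof of Theorem 1.1.* By Theorem 2.4, there is $T\ge T_0(G,\mu)$ such that $(\mu/18,T)$ is admissible. Apply Theorem 2.3. ∎

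*Proof of Theorem 1.2(b).* Fix an integer $T\ge T_0(G,1)$ with $M\le W$, and let $d(x,y)\le1$. Consider the particles that are at $x$ throughout $I_0$, are at $y$ throughout $I_1$, and jump at most once in the 0-th period. At density $\theta$, their number is Poisson with mean at least $c(G,T)\,\theta$. If one of them exists, then $\mathcal R_0(x,S,y)=I_1$ for every nonempty $S$. So $(\mu/18,T)$ is admissible for all large $\mu$, and Theorem 2.3 applies. ∎

For part (a) we count the genealogical paths of [KS05]. Let $X$ be a walk started from $o$.

**Lemma 7.1.** *For $t>0$ and a deterministic measurable set $A$ of space-time points with times in $[0,t]$,*
$$\mathbb P(\text{an infected particle visits }A)\le(1+\mu)\,e^{(2\mu+\mu^2/2)t}\;\mathbb P(X\text{ visits }A)^{1/2}.$$

*Proof.* Link an infected particle to the source by a chain of meetings with the fewest particles, taking each meeting as early as possible. The particles of this chain are distinct and its meeting times increase strictly. Each meeting occurs at time 0 or at a jump of one of the two particles involved. Splice the trajectories at these meetings.

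By the Mecke formula, a new particle can enter such a chain in three ways:

* with intensity $\mu$ at time 0;
* with intensity $\mu$ at each jump of the current particle;
* at rate $\mu$ by jumping onto the current particle.

In each case it continues as an independent walk from the current position. Let $N_t$ be the number of jumps of $X$ up to time $t$. The expected number of chains whose spliced path visits $A$ is then at most
$$(1+\mu)\,e^{\mu t}\,\mathbb E\big[(1+\mu)^{N_t};\,X\text{ visits }A\big].$$
Now use Cauchy–Schwarz and $\mathbb E(1+\mu)^{2N_t}=e^{(2\mu+\mu^2)t}$. ∎

*Proof of Theorem 1.2(a).* A walk stays put for one time unit with probability $e^{-1}$. Hence
$$\mathbb P\big(X\text{ visits }B_{cn}(o)\times[n-1,n]\big)\le e\,|B_{cn}|\,p_n\le e\,\Delta^{cn+1}e^{-\lambda_*n}.$$
Since $\mu<\lambda_*/6<1$, we have $2\mu+\mu^2/2\le3\mu<\lambda_*/2$. For small $c>0$, the bound of Lemma 7.1 for these sets is therefore summable in $n$. Borel–Cantelli finishes the proof. ∎

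**Remark 7.2.** Lemma 7.1 and the Poisson tail of $N_t$ show that, on every $G$ and for every $\mu$, there is $C(\mu)$ such that almost surely all infected particles lie in $B_{C(\mu)t}(o)$ for all large $t$.

## 8 Further work

**Sharpness on nonamenable graphs.** Theorem 1.2 leaves a range of intermediate densities. We do not know whether a single critical density separates its two regimes, or whether the infection can return to $o$ infinitely often without filling the graph linearly.

**Recovery.** After a failed step, Section 6 restarts from a particle that is still infected. With recovery this is no longer possible, and we leave open whether Theorem 1.1 has an analogue for small recovery rates.

## A Standard results

**Lemma A.1.** *Let $Y_i\ge0$ be independent with $\mathbb EY_i^2\le\sigma\,\mathbb EY_i<\infty$, and suppose that $\sum_i\mathbb EY_i\ge a>b\ge0$. Then*
$$\mathbb P\Big(\sum_iY_i\le b\Big)\le\exp\Big(-\frac{(a-b)^2}{2\sigma a}\Big).$$

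*Proof.* For $u\ge0$ we have $\mathbb Ee^{-uY_i}\le\exp\big(-u(1-u\sigma/2)\,\mathbb EY_i\big)$. Apply Markov's inequality with $u=(a-b)/(\sigma a)$. ∎

**Lemma A.2.** *The renewal probabilities of Section 3.2 satisfy $u_0=1$, $u_n=0$ for $0<n<s$, $u_n\le1/s$ for $n\ge1$, and $u_n\ge1/(4s)$ for $n\ge3s$.*

*Proof.* The first two statements are immediate. For $n\ge1$, $u_n$ is the average of $u_j$ over the $s$ integers $j\in(n-2s,n-s]$, where $u_j=0$ for $j<0$. At most one renewal falls among these integers, so $u_n\le1/s$.

The recursion gives $su_n=1$ on $[s,2s)$ and $su_n=(n-2s+1)/s$ on $[2s,3s)$. Hence $su_n\ge1/2$ on $[3s,4s)$. For $n\in[4s,5s)$, at least half of the averaged terms have $su_j\ge1/2$, so $su_n\ge1/4$. Induction extends this bound to all $n\ge5s$. ∎

## References

[ARHS] O. Angel, D. de la Riva, J. Hermon and Y. Shi. Existence and sharpness of the phase transition for the frog model on transitive graphs. arXiv:2512.06640.

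[BPP] I. Benjamini, R. Pemantle and Y. Peres. Unpredictable paths and percolation. *Ann. Probab.* 26 (1998).

[CD] J. T. Cox and R. Durrett. Oriented percolation in dimensions $d\ge4$: bounds and asymptotic formulas. *Math. Proc. Cambridge Philos. Soc.* 93 (1983).

[CL] C. F. Coletti and L. R. de Lima. The asymptotic shape theorem for the frog model on finitely generated abelian groups. arXiv:1908.10123.

[DGG] A. Drewitz, G. Gallo and P. Gracar. Lipschitz cutset for fractal graphs and applications to the spread of infections. arXiv:2311.03045.

[DS] D. Dauvergne and A. Sly. Spread of infections in a heterogeneous moving population. arXiv:2105.11947.

[GS19a] P. Gracar and A. Stauffer. Multi-scale Lipschitz percolation of increasing events for Poisson random walks. *Ann. Appl. Probab.* 29 (2019).

[GS19b] P. Gracar and A. Stauffer. Random walks in random conductances: decoupling and spread of infection. *Stochastic Process. Appl.* 129 (2019).

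[HMQS] J. Hermon, B. Morris, C. Qin and A. Sly. The social network model on infinite graphs. *Ann. Appl. Probab.* 30 (2020).

[KS05] H. Kesten and V. Sidoravicius. The spread of a rumor or infection in a moving population. *Ann. Probab.* 33 (2005).

[KS08] H. Kesten and V. Sidoravicius. A shape theorem for the spread of an infection. *Ann. of Math.* 167 (2008).

[KSz] J. Komlós and E. Szemerédi. Topological cliques in graphs II. *Combin. Probab. Comput.* 5 (1996).

[LP] G. Last and M. Penrose. *Lectures on the Poisson Process.* Cambridge University Press, 2018.

[PT] S. Popov and A. Teixeira. Soft local times and decoupling of random interlacements. *J. Eur. Math. Soc.* 17 (2015).

[W] W. Woess. *Random Walks on Infinite Graphs and Groups.* Cambridge University Press, 2000.
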